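\documentclass[12pt,oneside]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\detf}{{\det}^{\flat}}
\newcommand{\sdetf}{\mathrm{sdet}^{\flat}}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
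\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Axiom A flow, Milnor metric, and the Fried conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To an Axiom A flow without cycles on a closed manifold, and to a flat vector bundle, we attach a Milnor metric on the determinant line of the cohomology. It is built from the fixed points, the Ruelle zeta functions of the basic sets, and the resonant states at zero. We show that it differs from the Ray-Singer metric by the integral of a Mathai-Quillen current. This extends the theorem of Shen and Yu on Morse-Smale flows. For Anosov flows in any dimension, it proves the Fried conjecture in the form stated by Bismut and Shen.
\end{abstract}

\maketitle
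\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fried \cite{F87} proposed that the torsion of a flat vector bundle can be recovered from the closed orbits of a flow. Shen and Yu \cite{SY} established this principle for Morse-Smale flows. Here it is established for all Axiom A flows without cycles, a class which contains the Morse-Smale flows and the Anosov flows. The formula connects three objects:
\begin{itemize}
\item the Ray-Singer metric, which comes from the spectrum of the Hodge Laplacians;
\item a Milnor metric, which comes from the fixed points, the closed orbits and the resonant states of the flow;
\item the Mathai-Quillen current, pulled back by the vector field.
\end{itemize}

\subsection{Background}
Throughout, $X$ is a closed connected smooth manifold of dimension $m$, and $F$ is a flat complex vector bundle on $X$ with holonomy $\rho$. Put $\lambda=\det H^{\bullet}(X,F)$. Metrics $g^{TX}$ and $g^{F}$ determine the Ray-Singer metric $\|\cdot\|^{RS}_{\lambda}$. When $F$ is acyclic, $\|\mathbf 1\|^{RS}_{\lambda}$ is the analytic torsion $T_F$ of \cite{RS}. Cheeger \cite{Ch} and M\"uller \cite{M78,M93} identified this metric with a combinatorial one for unitary and for unimodular $F$. For arbitrary $F$, Bismut and Zhang \cite{BZ} compared it with the Milnor metric of a gradient flow.

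Let $V$ be a smooth vector field with flow $\phi_t$. A primitive hyperbolic closed orbit $\gamma$ has a period $\ell_\gamma$, an index $\ind(\gamma)=\mathrm{rk}\,E^u_\gamma$, and a sign $\Delta(\gamma)$, which is $1$ exactly when $E^u_\gamma$ is orientable. The Ruelle zeta function is
\begin{equation}\label{zeta}
R_\rho(s)=\prod_{\gamma}\det\big(1-\Delta(\gamma)\rho(\gamma)e^{-s\ell_\gamma}\big)^{(-1)^{\ind(\gamma)}},\qquad \mathrm{Re}\,s\gg1.
\end{equation}
Its meromorphic continuation is due to \cite{GLP,DZ} for Anosov flows and to \cite{DG16,DG18} for Axiom A flows, under orientability assumptions. In its original form, the Fried conjecture predicts $|R_\rho(0)|=T_F^{-1}$ for acyclic unitary $F$. This holds for the geodesic flows of locally symmetric spaces \cite{F86,MS,Sh}. For Anosov flows it is also known in dimension three under additional hypotheses \cite{SM,DGRS}, and near the geodesic flows of hyperbolic $3$-manifolds \cite{DGRS}. See \cite{JZ,HT} for further results in dimension three.

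If zero is a Pollicott-Ruelle resonance, this form of the conjecture can fail, as Becker and Lawton \cite{BL} have shown. A correction by the torsion of the resonant states was introduced by Chaubet and Dang \cite{CD} for contact Anosov flows. They proved that the ratio of the corrected value to the Turaev torsion is locally constant on the space of acyclic representations. For every Anosov flow and every $F$, Bismut and Shen \cite{BS} constructed a canonical non-zero element of $\lambda$, the Fried section, and proved its invariance under deformations. They conjectured that it has Ray-Singer norm $1$ when $F$ is unimodular. To our knowledge this conjecture has remained open, even when zero is not a resonance.

Shen and Yu \cite[Theorem 0.2]{SY} treated flows whose recurrence is finite. They defined a Milnor metric for a Morse-Smale flow, which may have both fixed points and closed orbits, and extended the Bismut-Zhang formula to it.

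\subsection{A Milnor metric for Axiom A flows}
Assume that $V$ satisfies Axiom A and has no cycles. No transversality, orientability or volume condition is imposed. A Smale filtration $(X^p)$ separates the basic sets and identifies $\lambda$ with $\bigotimes_p\det H^\bullet(X^{p+1},X^p,F)$. The factor of a fixed point is metrised by $g^F$, as in \cite{BZ,SY}.

The factor of any other basic set $K$ is the determinant of the finite dimensional complex $C_K$ of generalised resonant states at zero. Contraction by $V$ is exact on $C_K$, and so trivialises $\det C_K$. Multiplying this trivialisation by the leading Laurent coefficient at $0$ of the zeta function of $K$ gives an element $\sigma_K$, which we declare to have norm $1$. The resulting metric on $\lambda$ is denoted by $\|\cdot\|^{M}_{\lambda,V}$; see Section \ref{sMilnor}. For an Anosov flow with the trivial filtration, the construction of $\sigma_X$ is that of the Fried section in \cite{BS}, up to a sign and to the choice of the direction of time.

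\begin{prop}\label{introprop}
Suppose that $V$ has no fixed points and that zero is not a resonance, that is, $C_K=0$ for all $K$. Then $H^\bullet(X,F)=0$, the value $R_\rho(0)$ is finite and non-zero, and $\|\mathbf 1\|^M_{\lambda,V}=|R_\rho(0)|^{-1}$.
\end{prop}

\subsection{The main result}
Let $\psi(TX,\nabla^{TX})$ be the Mathai-Quillen current of the Levi-Civita connection, and put $\theta(F,g^F)=\Tr[(g^F)^{-1}\nabla^Fg^F]$.

\begin{thm}\label{main}
For every smooth Axiom A vector field $V$ without cycles, every flat bundle $F$, and all metrics $g^{TX},g^F$,
\begin{equation}\label{eqmain}
\log\left(\frac{\|\cdot\|^{RS,2}_{\lambda}}{\|\cdot\|^{M,2}_{\lambda,V}}\right)=-\int_X\theta(F,g^F)\,(-V)^*\psi(TX,\nabla^{TX}).
\end{equation}
\end{thm}

For a Morse-Smale field, the right-hand side is the one in \cite[Theorem 0.2]{SY}. The two Milnor metrics therefore coincide, and Theorem \ref{main} extends that theorem, which is not used in the proof. Recall that $(F,g^F)$ is unimodular if $\theta(F,g^F)=0$. The next two statements follow at once.

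\begin{cor}[The conjecture of Bismut and Shen]
If $V$ is Anosov and $(F,g^F)$ is unimodular, the Fried section has Ray-Singer norm $1$.
\end{cor}

\begin{cor}
Under the hypotheses of Proposition \ref{introprop},
\[
|R_\rho(0)|=T_F^{-1}\exp\Big(-\frac12\int_X\theta(F,g^F)\,(-V)^*\psi(TX,\nabla^{TX})\Big).
\]
In particular, the original Fried conjecture holds for every Anosov flow and every unitary $F$ for which zero is not a resonance.
\end{cor}

The proof deforms neither the flow nor the representation. Near a basic set we choose finitely many small transverse discs, and stop an orbit at each crossing with a probability given by a cutoff function. The associated transfer operator $\cL$ computes the zeta function. It does not commute with $d$, but
\[
(1-\cL)\,d=(d-n)\,(1-\cL),
\]
where $d-n$ is again a differential, and $n$ only involves orbits which graze the edges of the discs. Grazing is not recurrent, so $n$ strictly shifts a filtration. A Lefschetz principle shows that this filtration alone determines the determinant of $1-\cL$. The filtration comes from a Morse function which decreases along the flow outside some flow boxes, and the Bismut-Zhang theorem then applies.

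Several ideas are borrowed. Replacing recurrence by pairs of critical points goes back to Franks \cite{Fr79}; it is the strategy of \cite{SY}, and appears in circle-valued Morse theory in the work of Hutchings and Lee \cite{HL}. The treatment of flat determinants is a Fourier series version of the method of Kitaev \cite{Ki} and Baladi-Tsujii \cite{BT}. Commutators of $d$ with weighted transfer operators occur in kneading theory \cite{Ba}. We also use Lyapunov quadratic forms \cite{Le}, averaged Poincar\'e operators \cite{CM}, and the homological perturbation lemma \cite{Cr}.

\subsection{Organisation of the paper}
Section \ref{S1} contains the algebraic and analytic tools. Section \ref{S2} constructs the discs, the Morse function and the transfer operator of a basic set. In Section \ref{S3} we define the Milnor metric, prove Proposition \ref{introprop}, and compare $\sigma_K$ with the Morse function. Theorem \ref{main} is proved in Section \ref{S4}.

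\section{Preliminaries}\label{S1}

No dynamics appears in this section. Section \ref{sDL} fixes conventions on determinant lines, Section \ref{sFD} constructs the flat determinant of a class of operators, and Section \ref{sLP} computes it for chain maps.

\subsection{Determinant lines}\label{sDL}
Graded spaces have finitely many non-zero components. For a finite dimensional graded space $E$ and an automorphism $P$, put
\[
\det E=\bigotimes_k(\det E^k)^{(-1)^k},\qquad \sdet P=\prod_k\det(P|_{E^k})^{(-1)^k}.
\]
Elements of determinant lines, and isomorphisms between such lines, are considered \emph{up to sign}.

We use the following facts from \cite{KM}; compare \cite[Section 1]{SY}. A finite dimensional complex has a canonical isomorphism $\det E\simeq\det H(E)$. If a complex has a finite filtration whose graded pieces have finite dimensional cohomology, there is a \emph{fusion} isomorphism $\det H(E)\simeq\bigotimes_k\det H(\gr_kE)$. Fusion is natural, is compatible with the first isomorphism, and does not depend on the order in which the pieces are fused. In particular, for a short exact sequence of filtered complexes which is exact on the graded pieces, one may fuse first along the sequence or first along the filtration.

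Let $P,P'$ be degree preserving linear maps. A morphism $(a,b):P\to P'$ is a pair of degree preserving maps with $P'a=bP$. It is a \emph{quasi-isomorphism} if it is bijective on kernels and on cokernels. For Fredholm $P$, set
\[
\Det P=\det\ker P\otimes(\det\coker P)^{-1}.
\]
Quasi-isomorphisms identify these lines. If $P$ is an endomorphism of a finite dimensional $E$, then $\Det P\simeq\det E\otimes(\det E)^{-1}=\bC$, and $\tau(P)\in\Det P$ denotes the element corresponding to $1$. For invertible $P$, we have $\tau(P)=\sdet P$.

Let $(E,d)$ be a complex and $E_h\subset E$ a graded subspace. Then $d$ induces $\bar d:E_h^\bullet\to(E/E_h)^{\bullet+1}$. The subspaces $\ker\bar d\subset E_h+dE_h\subset E$ are subcomplexes. The first quotient is acyclic, and the second is $\coker\bar d$ shifted by one degree. If $\bar d$ is Fredholm, fusion gives
\begin{equation}\label{pair}
\det H(E)\simeq\Det\bar d.
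\end{equation}
A chain map which respects the subspaces, and induces a quasi-isomorphism between the maps $\bar d$, is a quasi-isomorphism and commutes with \eqref{pair}. Two cases will occur.
\begin{itemize}
\item The space $E$ has an exact differential $\iota$ of degree $-1$, and $E_h=\ker\iota$. Identifying $E/E_h$ with $E_h$ by $\iota$, we get $\bar d=(d\iota+\iota d)|_{E_h}$.
\item The complex $E$ is the cone of a chain map $P:(A,d)\to(A,d')$. Thus $\Cone(P)^k=A^k\oplus A^{k-1}$, with differential $(a,b)\mapsto(da,-Pa-d'b)$. Take $E_h=A\oplus0$, so that $\bar d=-P$. If both cohomologies are finite dimensional, then
\begin{equation}\label{cone}
\Det P\simeq\det H(\Cone(P))\simeq\det H(A,d)\otimes\det H(A,d')^{-1}.
\end{equation}
If $A$ is finite dimensional, $\tau(P)$ corresponds to $\det H(A,d)\simeq\det A\simeq\det H(A,d')$.
\end{itemize}

\subsection{Flat determinants}\label{sFD}
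Let $\Sigma$ be a finite disjoint union of closed round discs $\Sigma_i\subset\bR^{m-1}$ (points if $m=1$). Embed each in a large flat torus, and let $\bT$ be the disjoint union of these tori. For each $i$, fix a real quadratic form $q_i$ with constant coefficients on covectors. Together they define a function $q$ on $T^*\bT$.

Forms and currents take values in a fixed space $\bC^{\mathrm{rk}F}$. Let $A$ be the space of smooth forms on $\Sigma$. Let $\cD'_+$ be the space of currents on $\bT$ with wave front set in $\{q\geq0\}$, and let $\cA$ be the space of their restrictions to the interior $\mathring\Sigma$. For wave front sets we refer to \cite[Chapter 8]{Ho}.

\begin{defin}
An operator $M:A\to A$ belongs to $\fH$ if it is induced by an $L^2$-bounded operator $\wM$ on $\bT$ whose kernel is supported in the product of $\bT$ with a compact subset of $\mathring\Sigma$, and
\begin{equation}\label{WF}
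\WF'(\wM)\subset\{(x,\xi;x',\eta):\ \xi\neq0,\ \eta\neq0,\ q(\xi)>q(\eta)\}.
\end{equation}
We call $M$ \emph{smoothing} if this kernel can be taken smooth.
\end{defin}

By the composition rule for wave front sets, $\fH$ is an algebra and acts on $\cA$. Let $\widehat M(\xi,\eta)$ be the matrix of $\wM$ in the Fourier basis. By \eqref{WF}, for some $\epsilon>0$ it decays rapidly on the set
\begin{equation}\label{region}
q(\xi)-q(\eta)\leq\epsilon(|\xi|^2+|\eta|^2).
\end{equation}
The flat trace $\Tr^\flat M$ is the integral over the diagonal of the trace of the kernel. It does not depend on the lift $\wM$, and it equals $\sum_\xi\Tr\widehat M(\xi,\xi)$. Since $d$ is diagonal in the Fourier basis, the alternating sum of the flat traces in all degrees satisfies
\begin{equation}\label{str}
\Tr^\flat_s(dM+Md)=0\qquad\text{for $M\in\fH$ of degree $-1$}.
\end{equation}
A family in $\fH$ or in $\cA$ is called holomorphic if it has lifts with holomorphic Fourier coefficients, for which the supports, cones and bounds involved are locally uniform.

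\begin{prop}\label{flat}
Let $M\in\fH$ preserve the degree. In each degree the following hold.
\begin{enumerate}
\item The function $\detf(1-zM)=\exp\big(-\sum_{j\geq1}z^j\Tr^\flat M^j/j\big)$ is defined for small $z$, and extends to an entire function.
\item On $\cA$, the operator $1-M$ is Fredholm of index $0$, and its cokernel is spanned by $A$. It is invertible if and only if $\detf(1-M)\neq0$.
\item The function $\detf$ is multiplicative. If $1-M$ is invertible and $R$ is smoothing of finite rank, then $\detf(1-M+R)=\detf(1-M)\det(1+(1-M)^{-1}R)$.
\item For holomorphic families $M_s\in\fH$ and $v_s\in\cA$, the function $\detf(1-M_s)$ is holomorphic. If it is not identically zero, $\detf(1-M_s)\,(1-M_s)^{-1}v_s$ extends to a holomorphic family.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa(\xi)=\lfloor h^{-1}\operatorname{arcsinh}q(\xi)\rfloor$. If $\kappa(\xi)\leq\kappa(\eta)$, then $q(\xi)-q(\eta)\leq h(1+|q(\xi)|+|q(\eta)|)$. For small $h>0$, such pairs of lattice points satisfy \eqref{region}. Write $\wM=T+S$, where $T$ retains the matrix entries with $\kappa(\xi)>\kappa(\eta)$. Then $S$ has a smooth kernel.

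For $\Lambda>1$, let $\cH_\Lambda$ be the Hilbert space of currents $v$ with $\Lambda^{-\kappa(\xi)}\hat v(\xi)\in\ell^2$. The weight and its inverse are polynomially bounded, so $S$ is of trace class on $\cH_\Lambda$. The part of $T$ which raises $\kappa$ by exactly $j$ is an orthogonal sum of blocks of $\wM$. Its norm on $\cH_\Lambda$ is thus at most $\Lambda^{-j}\|\wM\|_{L^2}$, and
\[
\|T\|_{\cH_\Lambda}\leq\|\wM\|_{L^2}/(\Lambda-1).
\]
The Fredholm determinant $\det(1-z(1-zT)^{-1}S)$ is holomorphic for $|z|\,\|T\|<1$. Near $0$, its logarithmic derivative is $-\sum_jz^{j-1}\Tr(\wM^j-T^j)$. The matrix of $T^j$ has zero diagonal, so $\Tr(\wM^j-T^j)=\Tr^\flat M^j$. Letting $\Lambda\to\infty$ proves (1). It also gives
\begin{equation}\label{fred}
\detf(1-M)=\det\big(1-(1-T)^{-1}S\big).
\end{equation}
This argument applies to any splitting $\wM=T+S$ on $\cH_\Lambda$ in which $T$ strictly raises $\kappa$, $\|T\|<1$, and $S$ is of trace class. For large $\Lambda$, a product $(1-T)(1-T')$ is again of the form $1-T''$ with such a $T''$. Hence (3) follows from the multiplicativity and conjugation invariance of Fredholm determinants.

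By \eqref{WF}, the operator $\wM$, and hence $T$, maps $\cD'_+$ to currents whose wave front set lies in $\{q>0\}$. Such a current belongs to $\cH_\Lambda$ for all large $\Lambda$. Conversely, a current which belongs to $\cH_\Lambda$ for all large $\Lambda$ lies in $\cD'_+$. So $1-T$ is invertible on $\cD'_+$, with inverse $1+(1-T)^{-1}T$. Now write
\[
1-\wM=(1-S(1-T)^{-1})(1-T).
\]
The first factor is the identity modulo smooth forms. Its kernel and cokernel on $\cD'_+$ and on $\cH_\Lambda$ are therefore those on smooth forms. This proves (2) on $\cD'_+$. It passes to the quotient $\cA$, because $\wM$ kills the currents which vanish on $\mathring\Sigma$.

For (4), choose $h$ and $\Lambda$ locally uniformly in $s$, and write $(1-\wM_s)^{-1}v_s=v_s+(1-\wM_s)^{-1}\wM_sv_s$. The family $\wM_sv_s$ is holomorphic in $\cH_\Lambda$ for all large $\Lambda$. We conclude by \eqref{fred} and Cramer's rule for Fredholm determinants.
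\end{proof}

By (4), the poles of $(1-zM)^{-1}v$ at $z=1$ have bounded order, so the kernels of $(1-M)^j$ stabilise. Together with (2), this gives for large $j$ the Fitting decomposition
\begin{equation}\label{fitting}
\cA=\ker(1-M)^j\oplus(1-M)^j\cA.
\end{equation}
On the second summand, $1-zM$ has a holomorphic inverse near $z=1$. We write $\sdetf$ for the alternating product of $\detf$ over all degrees.

Let $P\in1+\fH$ preserve the degree. By (2), we can choose a finite dimensional graded space $N$, a map $R_-:N\to A$, and a map $R_+:\cA\to N$ given by test forms on $\mathring\Sigma$, such that $\widehat P=P+R_-R_+$ is invertible. Put $p=1-R_+\widehat P^{-1}R_-$. Then
\begin{equation}\label{grushin}
(R_+,R_+\widehat P^{-1}):P\longrightarrow p
\end{equation}
is a quasi-isomorphism. We use it to define
\[
\tau(P)=\sdetf(\widehat P)\,\tau(p)\in\Det P.
\]
The next lemma computes $\tau(P)$ without reference to $R_\pm$.

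\begin{lem}\label{reduction}
For $z$ near $z_0$, let $P_z\in1+\fH$ be a holomorphic family, invertible for $z\neq z_0$. Let $p'_z$ be a holomorphic family of endomorphisms of a finite dimensional graded space. Let $p'_z\to P_z$ be a holomorphic family of morphisms which is a quasi-isomorphism at $z_0$. Then, in each degree, $\detf P_z/\det p'_z$ has a finite non-zero limit at $z_0$, and
\[
\tau(P_{z_0})=\Big(\lim_{z\to z_0}\frac{\sdetf P_z}{\sdet p'_z}\Big)\,\tau(p'_{z_0}).
\]
\end{lem}

\begin{proof}
We may work in one degree. Use for all $z$ the maps $R_\pm$ chosen for $P_{z_0}$. Composing with \eqref{grushin} gives a holomorphic family of quasi-isomorphisms $p'_z\to p_z$ in finite dimension. It sends $\tau(p'_z)$ to $t(z)\tau(p_z)$. Here $t(z)^{\pm1}$ is the torsion of the acyclic mapping cone, so $t$ is holomorphic and non-zero. For $z\neq z_0$, we have $t(z)=\det p'_z/\det p_z$, and $\detf P_z=\detf\widehat P_z\det p_z$ by Proposition \ref{flat}(3). Hence $\detf P_z/\det p'_z=\detf\widehat P_z/t(z)$, which proves both claims.
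\end{proof}

\subsection{A Lefschetz principle}\label{sLP}
Let $\varphi$ be a smooth function on $\Sigma$. Let $c_0<\dots<c_\nu$ be regular values, with $c_0<\varphi\leq c_\nu$ and $\partial\Sigma=\{\varphi=c_\nu\}$. Denote by $A^{(k)}$ the space of forms vanishing on $\{\varphi\leq c_k\}$, and put $A^{(k)}=0$ for $k>\nu$. Suppose that $n\in\fH$ has degree $1$, and that
\begin{equation}\label{shift}
nA^{(k)}\subset A^{(k+2)}\quad(k\geq0),\qquad d'=d-n\ \text{ satisfies }\ d'^2=0.
\end{equation}
The filtered complexes $(A,d)$ and $(A,d')$ have the same graded pieces. Fusion therefore gives an isomorphism $\det H(A,d)\simeq\det H(A,d')$, that is, an element
\[
\sigma_\varphi\in\det H(A,d)\otimes\det H(A,d')^{-1}.
\]

\begin{thm}\label{lefschetz}
The inclusion $A\subset\cA$ is a quasi-isomorphism for $d$ and for $d'$. If $P\in1+\fH$ preserves the degree and $Pd=d'P$, then \eqref{cone}, applied to $\cA$, maps $\tau(P)$ to $\sigma_\varphi$.
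\end{thm}

\begin{proof}
\emph{Step 1: a filtered contraction.} Let $Y$ be a vector field on $\bT$ equal to $-\nabla\varphi$ on $\Sigma$. For $0\leq t\leq1$ and $y\in\bR^{m-1}$ with $|y|\leq1$, put
\[
\psi_{t,y}(x)=x+\epsilon t\,(Y(x)+\delta y).
\]
Choose first $\delta>0$, then $\epsilon>0$, small. These maps then preserve each set $\{\varphi\leq c_k\}$, and send $\Sigma$ into $\mathring\Sigma$ for $t>0$. Average the homotopy formula between $\psi_{0,y}^*=1$ and $\psi_{1,y}^*$ against a smooth probability density supported in $|y|<1$. We obtain
\[
dG_0+G_0d=1-S,
\]
where $S$ is smoothing, and $G_0$ and $S$ preserve the filtration. The operator $G_0$ has the symbol $\int_0^1e^{i\epsilon t\langle Y(x),\xi\rangle}a(x,t,t\xi)\,dt$, with $a$ smooth and Schwartz in its last variable. It is therefore pseudodifferential of order $-1$. It acts on $\cA$, and $G_0\fH$ and $\fH G_0$ are contained in $\fH$.

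Let $\pi$ be the Riesz projector of the compact operator $S$ at the eigenvalue $1$, and put $A_0=\pi A$. Then $\pi$ is smoothing of finite rank, commutes with $d$, and preserves the filtration. The operator
\[
G=(1-\pi)G_0(1-S+\pi)^{-1}(1-\pi)
\]
preserves the filtration, differs from $G_0$ by a smoothing operator, and satisfies
\begin{equation}\label{sdr}
dG+Gd=1-\pi,\qquad G\pi=\pi G=0.
\end{equation}

\emph{Step 2: conjugating $d'$.} By \eqref{shift}, $Gn$ is nilpotent. Define
\[
i'=(1-Gn)^{-1}|_{A_0}:A_0\to A,\qquad d_0'=d-\pi ni':A_0\to A_0.
\]
The relation $d'^2=0$ gives $nd'=-dn$. With \eqref{sdr}, we find
\[
(1-Gn)d'i'=di'-ni'+Gdni'=d(1-Gn)i'-\pi ni'=d'_0.
\]
Thus $d'i'=i'd'_0$, and $d_0'^2=0$. Put $d''=d_0'\pi+d(1-\pi)$ and
\[
U=i'\pi+d'G+Gd=1+(i'-1)\pi-nG.
\]
Both $d'U$ and $Ud''$ equal $i'd'_0\pi+d'Gd$. The operator $U-1$ lies in $\fH$ and maps $A^{(k)}$ into $A^{(k+2)}$. It is therefore nilpotent, and the kernels of its powers vanish near the diagonal. Hence $U^{-1}\in1+\fH$, and $\detf U=1$ in each degree.

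By \eqref{sdr}, $\ker\pi$ is contractible, both in $A$ and in $\cA$. So the inclusion of $(A_0,d)$, and the map $i'=U|_{A_0}$ on $(A_0,d_0')$, are quasi-isomorphisms into either space. This proves the first assertion. These two maps into $A$ are filtered, and induce the same quasi-isomorphism on the graded pieces. Consequently $\sigma_\varphi$ is the isomorphism
\begin{equation}\label{finite}
\det H(A_0,d)\simeq\det A_0\simeq\det H(A_0,d'_0).
\end{equation}

\emph{Step 3: the determinant.} Put $M=1-U^{-1}P\in\fH$ and $M_1=(1-\pi)M(1-\pi)$. Since $(1-M)d=d''(1-M)$, the operator $M_1$ commutes with $d$. By \eqref{sdr}, $M_1^j=d(GM_1^j)+(GM_1^j)d$. So \eqref{str} gives
\begin{equation}\label{one}
\sdetf(1-zM_1)=1.
\end{equation}
By \eqref{fitting}, the complex $\ker\pi\subset\cA$ splits into subcomplexes $N_0\oplus N_1$. Here $N_0$ is finite dimensional, and $1-M_1$ is nilpotent on $N_0$ and invertible on $N_1$. Both summands are acyclic. In particular $\sdet(1-zM_1|_{N_0})=1$.

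Put $N=A_0\oplus N_0$, and let $(T_{ij})_{i,j\in\{0,1\}}$ be the blocks of $1-zM$ in $\cA=N\oplus N_1$. For $z$ near $1$, set
\[
p'_z=T_{00}-T_{01}T_{11}^{-1}T_{10},\qquad a_z=1-T_{11}^{-1}T_{10}:N\to\cA.
\]
Then $(a_z,U)$ is a holomorphic family of quasi-isomorphisms from $p'_z$ to $P_z=U(1-zM)$. For $z\neq1$, let $p''_z$ be the Schur complement of $1-zM$ on $A_0$ along $\ker\pi$. The operator $M-M_1$ is smoothing of finite rank. So Proposition \ref{flat}(3) and \eqref{one} give $\sdetf P_z=\sdet p''_z$. Eliminating $N_0$ from $p'_z$ also gives $\sdet p'_z=\sdet p''_z$. By Lemma \ref{reduction}, $\tau(P)$ is the image of $\tau(p'_1)$.

At $z=1$ all the blocks are chain maps. Thus $p'_1:(N,d)\to(N,d'')$ and $a_1$ are chain maps. As $N_1$ is acyclic, $a_1$ induces the same map in cohomology as the inclusion. So $\tau(P)$ corresponds to $\det H(N,d)\simeq\det N\simeq\det H(N,d'')$. The acyclic summand $N_0$ has the same differential on both sides, and cancels. What remains is \eqref{finite}.
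\end{proof}

\section{Poincar\'e sections and transfer operators}\label{S2}

After recalling Smale filtrations in Section \ref{sA}, we fix one basic set. Sections \ref{sB} and \ref{sMF} construct flow boxes and a Morse function adapted to them. The transfer operator is defined in Section \ref{sT}. It is related to the zeta function in Section \ref{sZ}, and to the de Rham complex in Section \ref{sC}.

\subsection{Axiom A flows}\label{sA}
A compact invariant set $K$ without fixed points is \emph{hyperbolic} if there is a continuous invariant splitting $TX|_K=\bR V\oplus E^u\oplus E^s$ in which $d\phi_t$ contracts $E^s$, and $d\phi_{-t}$ contracts $E^u$, exponentially as $t\to+\infty$. The index of a hyperbolic fixed point is $\dim E^u$.

An Axiom A flow without cycles admits a \emph{Smale filtration} \cite{Sm,PS,Fr82}. This is a sequence
\[
\varnothing=X^0\subset X^1\subset\dots\subset X^{p_0}=X
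\]
of compact submanifolds of codimension $0$, with $X^p\subset\mathring X^{p+1}$, such that:
\begin{itemize}
\item $V$ points strictly into $X^p$ along $\partial X^p$;
\item the maximal invariant subset $K_p$ of $W_p=X^{p+1}\setminus\mathring X^p$ is a hyperbolic fixed point, or a hyperbolic set without fixed points.
\end{itemize}
Nothing else about $V$ will be used; in particular $K_p$ need not be transitive. For an Anosov flow, one may take $p_0=1$.

In the rest of this section, $K=K_p$ is not a fixed point and $W=W_p$. Then $V$ has no zero on $W$, and an orbit segment with both ends in $W$ is contained in $W$. For a covector $\xi$ at $x$, let $\xi_t={}^t(d\phi_t)^{-1}\xi$ be its transport to $\phi_t(x)$.

\subsection{Flow boxes}\label{sB}
A \emph{box} is a chart $B\simeq\{(y,u)\in\bR^{m-1}\times\bR:|y|\leq4,\ |u|\leq3\}$ in which $V$ is a positive constant multiple of $\partial_u$. Its \emph{core} is $\{|y|<1,\ |u|<1\}$, and its \emph{disc} is $\{u=-1\}$. Over the disc, we identify the covectors annihilating $V$ with the covectors of the disc.

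\begin{lem}\label{boxes}
There are finitely many disjoint boxes $B_i\subset\mathring W$ with discs $D_i$, constant quadratic forms $q_i$, and $\epsilon_0>0$, with the following properties.
\begin{enumerate}
\item[(a)] Every forward orbit from $W$ meets a core or $\mathring X^p$ within a bounded time.
\item[(b)] If $\xi(V)=0$, $t>0$, and $\xi,\xi_t$ lie over $D_i,D_j$, then
\[
q_i(\xi)-q_j(\xi_t)\geq\epsilon_0(|\xi|^2+|\xi_t|^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
On covectors annihilating $V$, put $q_*(\xi)=\int_0^T(|\xi_{-t}|^2-|\xi_t|^2)\,dt$. Then
\[
\partial_tq_*(\xi_t)|_{t=0}=2|\xi|^2-|\xi_T|^2-|\xi_{-T}|^2.
\]
By hyperbolicity, for large $T$ this is at most $-|\xi|^2$ over a neighbourhood $\mathcal U$ of $K$. There is a smaller neighbourhood $\mathcal U'\subset\mathring W$ such that orbit segments with both ends in $\mathcal U'$ stay in $\mathcal U$. Otherwise, a limit of points on such segments would lie outside $K$ and have its whole orbit in $W$.

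Choose finitely many disjoint boxes in $\mathcal U'$ whose cores meet every orbit of $K$. Disjointness is arranged, as in \cite{BW}, by subdividing transverse discs and shifting the pieces along the flow. In each of these boxes, cover $\{|y|\leq1\}$ by open balls of small radius $\varrho$ centred on a lattice. Colour the balls so that, for balls of one colour, the concentric closed balls of radius $4\varrho$ are disjoint. The number of colours can be taken to depend only on $m$. Assign disjoint closed $u$-intervals to the colours, independently of $\varrho$. The $B_i$ are the products of the balls of radius $4\varrho$ with their intervals, rescaled linearly.

The cores of the $B_i$ meet every orbit of $K$. A forward orbit which stays in $W$ accumulates on an orbit of $K$, so (a) follows by compactness. The transit time between discs has a positive lower bound independent of $\varrho$. Integrating the derivative of $q_*$ therefore gives $q_*(\xi)-q_*(\xi_t)\geq2\epsilon_0(|\xi|^2+|\xi_t|^2)$, with $\epsilon_0$ independent of $\varrho$. Let $q_i$ be $q_*$ with its coefficients frozen at the centre of $D_i$. The error is $O(\varrho)|\xi|^2$, so (b) holds for small $\varrho$.
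\end{proof}

\subsection{A Morse function}\label{sMF}

\begin{prop}\label{morse}
There are concentric closed discs $\Sigma_i\subset\mathring D_i$ of radius greater than $2$, with union $\Sigma$, a function $\chi\in C_c^\infty(\mathring\Sigma,[0,1])$ equal to $1$ for $|y|\leq2$, Morse functions $f$ on $W$ and $f_-\leq f_+$ on $\Sigma$, and constants $c_*,\delta_0>0$, such that the following hold.
\begin{enumerate}
\item We have $|f|\leq c_*$ and $-c_*<f_\pm\leq c_*$. The level sets $f=-c_*$, $f=c_*$ and $f_\pm=c_*$ are regular, and equal $\partial X^p$, $\partial X^{p+1}$ and $\partial\Sigma$. Outside the interiors of the boxes, $Vf<0$.
\item For $|y|\leq2$, the function $u\mapsto f(y,u)$ has exactly two critical points: a non-degenerate local minimum $f_-(y)$ at $u=-1$, and a non-degenerate local maximum $f_+(y)$ at $u=1$. The critical points of $f_\pm$ lie in $|y|<2$. The critical points of $f$ are the corresponding points $(y,\pm1)$, and their values are distinct.
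\item We have $f\leq f_-$ on $\Sigma$, $f=f_-$ on $\supp\chi$, and $f_-=f_+$ on $\supp d\chi$.
\item Follow the orbit of $x\in\Sigma$ until it returns to $\{\chi=1\}$ or reaches $X^p$. Along this segment $f\leq f_+(x)$. From the moment it leaves the box of $x$, we have $f\leq f_+(x)-\delta_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta\geq0$ be a smooth function on $X$ which is positive exactly on the cores and on $\mathring X^p$. Put $f_0=-\int_0^T(T-t)\,\beta\circ\phi_t\,dt$. Then $Vf_0=T\beta-\int_0^T\beta\circ\phi_t\,dt$. By Lemma \ref{boxes}(a), for large $T$ this is negative on $W$ outside the cores.

We modify $f_0$ in each box. Put $a(y)=f_0(y,-2)$ and $b(y)=f_0(y,2)$, so that $b<a$ for $|y|\geq1$. Adding to $(a+b)/2$ a small radial function with a large derivative at $|y|=2$, we obtain a function $g$ with the following two properties: $b<g<a$ for $|y|\geq1$, and $g$ has positive radial derivative on an annulus $2\leq|y|\leq\varrho_3<3$. Fix $2<\varrho_1<\varrho_2<\varrho_3$.

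Let $\mu(|y|)$ be smooth and non-increasing, equal to $1$ for $|y|\leq2$ and to $-1/3$ for $|y|\geq\varrho_1$. Let $\alpha(y)>0$ be smooth, large for $|y|\leq1$, and equal to a small constant for $|y|\geq3/2$. Set
\[
f(y,u)=g(y)+\alpha(y)\,(3\mu(|y|)u-u^3),\qquad|u|\leq3/2.
\]
Then $\partial_uf=3\alpha(\mu-u^2)$, which is negative if $|u|>1$ or $|y|\geq\varrho_1$. Moreover,
\[
f(y,-3/2)<a(y),\qquad f(y,3/2)>b(y).
\]
Indeed, for $|y|\leq2$ the left-hand sides are $g\mp\frac98\alpha$, and for $|y|\geq2$ the function $\alpha$ is small. We can thus extend $f$ to the box, with $\partial_uf<0$ for $|u|\geq3/2$ and $f=f_0$ for $|u|\geq2$. On $3\leq|y|\leq4$, we interpolate between $f$ and $f_0$ by a cutoff depending only on $y$. This preserves $\partial_uf<0$. Outside the boxes, put $f=f_0$.

Let $\Sigma_i$ have radius $\varrho_3$. Take $\chi$ equal to $1$ exactly on $|y|\leq\varrho_1$, and supported in $|y|<\varrho_2$. Put
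\[
f_-=f(\cdot,-1)=g+\alpha(1-3\mu),\qquad f_+=g+2\alpha.
\]
Then $f_-\leq f_+$, with equality for $|y|\geq\varrho_1$. As $\alpha$ is small on the annulus, the radial derivatives of $f_\pm$, and that of $f$ for $|u|\leq3/2$, are positive there. For $|y|\leq2$ we have $f_\pm=g\pm2\alpha=f(\cdot,\pm1)$. A small perturbation of $g$ and $\alpha$ in $|y|<2$ makes $f_\pm$ Morse, with all critical values distinct. This gives (2) and (3).

Since $3\mu u-u^3\leq2$ for $u\geq-1$, we have $f(y,u)\leq f_+(y)$ for $u\geq-1$, with strict inequality at $u=3$. Once an orbit has left the box, $f$ can increase along it only after it crosses $\Sigma$ at a point with $|y|<\varrho_1$, and there $\chi=1$. This gives (4).

Finally, take $c_*$ large. Change $f$ in collars of $\partial W$, keeping $Vf<0$. Increase $f_-=f_+$ on $\varrho_2\leq|y|\leq\varrho_3$, keeping the radial derivative positive. This achieves (1) without affecting (2)--(4).
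\end{proof}

Fix a flat frame of $F$ on each box. The discs $\Sigma_i$ and the forms $q_i$ define $A$, $\cA$ and $\fH$ as in Section \ref{sFD}.

\subsection{The transfer operator}\label{sT}
Let $\iota$ be contraction by $V$, and put $L=d\iota+\iota d$. Define
\[
\Gamma_K=\{(x,\xi):\ \xi\neq0,\ \phi_t(x)\in W\text{ for all }t\geq0,\ \xi_t\to0\text{ as }t\to+\infty\}.
\]
Covectors in $\Gamma_K$ annihilate $V$. For an Anosov flow, $\Gamma_X$ consists of the non-zero covectors annihilating $\bR V\oplus E^s$. Lemma \ref{boxes} has the following consequence.
\begin{itemize}
\item[$(*)$] Let $\xi\neq0$ annihilate $V$ and lie over a forward orbit contained in $W$. If $q(\xi_t)\geq0$ at every later crossing of $\mathring\Sigma$, then $\xi\in\Gamma_K$. Conversely, $q_i>0$ on $\Gamma_K$ over $D_i$.
\end{itemize}
Indeed, in the first case (b) shows that the sum of $|\xi_t|^2$ over the crossings converges, and by (a) the gaps between crossings are bounded. In the second case, $q(\xi_t)$ decreases strictly to $0$ along the crossings.

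Let $\Omega$ be the space of smooth $F$-valued forms on $\mathring X^{p+1}$ which vanish near $X^p$. Its cohomology is $H^\bullet(X^{p+1},X^p,F)$. Let $\cD\supset\Omega$ be the space of currents on $\mathring X^{p+1}$ which vanish near $X^p$ and have wave front set in $\Gamma_K$. A pseudodifferential parametrix for $d$, supported close enough to the diagonal, shows that each cocycle of $\cD/\Omega$ is exact. So $\Omega\subset\cD$ is a quasi-isomorphism.

Since $V\neq0$ on $W$, the differential $\iota$ is exact on both spaces. Denote its kernels by $\Omega_h$ and $\cD_h$. In a box, the elements of $\cD$ are smooth functions of $u$ with values in currents in $y$. By $(*)$, pull-back to $\Sigma$ defines $r:\cD\to\cA$.

For $x\in W$, let $0=t_0<t_1<t_2<\cdots$, where the $t_l$ with $l\geq1$ are the times at which the forward orbit meets $\Sigma$. If there are only $l$ such times, put $t_{l+1}=\infty$. Set
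\[
\Phi_l(x)=\phi_{t_l(x)}(x),\qquad\chi_l=\chi\circ\Phi_l,\qquad w_l=(1-\chi_1)\cdots(1-\chi_l),\qquad w_0=1.
\]
Thus $w_l$ is the probability of passing $l$ crossings without being stopped. For $s\in\bC$, $\omega\in\Omega_h$ and $v\in A$, define
\begin{equation}\label{QI}
Q_s\omega=\sum_{l\geq0}w_l\int_{t_l}^{t_{l+1}}e^{-st}\phi_t^*\omega\,dt,\qquad
I_sv=\sum_{l\geq1}w_{l-1}\chi_l\,e^{-st_l}\Phi_l^*v.
\end{equation}
By Lemma \ref{boxes}(a), only bounded times contribute. Crossings outside $\supp\chi$ do not affect these sums. Locally, it therefore suffices to list crossings of $\mathring\Sigma$, and these depend smoothly on $x$. So \eqref{QI} defines forms killed by $\iota$, which are smooth off $\Sigma$ and up to $\Sigma$ from either side. The same formulas apply to $\omega\in\cD_h$ and $v\in\cA$.

Let $J_s\omega$ and $\cL_sv$ be the restrictions to $\Sigma$ of $Q_s\omega$ and $I_sv$ from the side $u>-1$. We call $\cL_s$ the \emph{transfer operator}, and put
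\[
P_s=1-\cL_s.
\]
The operator $\cL_s$ is a finite sum of terms $v\mapsto a_s\Phi^*v$, where $\Phi$ is a local diffeomorphism between discs induced by the flow. By Lemma \ref{boxes}(b), it is a holomorphic family in $\fH$. By $(*)$, $J_s\omega$ is a holomorphic family in $\cA$ for each $\omega\in\cD_h$.

Off $\Sigma$, we have $(s-L)Q_s\omega=\omega$ and $(s-L)I_sv=0$. The restriction of $Q_s\omega+I_sv$ to $\Sigma$ from the side $u<-1$ is
\begin{equation}\label{jump}
\chi v+(1-\chi)(J_s\omega+\cL_sv).
\end{equation}
Finally, integration by parts in \eqref{QI} gives, for $\omega\in\cD_h$,
\begin{equation}\label{parts}
\omega=Q_s(s-L)\omega+I_sr\omega,\qquad P_sr\omega=J_s(s-L)\omega.
\end{equation}

\begin{lem}\label{onto}
Every element of $A$ equals $J_s\omega$ for some $\omega\in\Omega_h$ supported in the slabs $\{-1<u<0\}$ of the boxes.
\end{lem}

\begin{proof}
Let $v$ be a compactly supported form on $\bigcup_i\mathring D_i$. Let $\omega$ be $v(y)$ times a bump function of $u\in(-1,0)$ in each box. With a suitable normalisation of the bump, the restriction of $Q_s\omega$ to $\bigcup_iD_i$ from the side $u>-1$ is $v+\mathcal Nv$, where $\mathcal N$ collects the later passages through the slabs. Let $\zeta\in C_c^\infty(\bigcup_i\mathring D_i)$ be $1$ on $\Sigma$. A term of $(\zeta\mathcal N)^j$ involves an orbit segment with $j$ passages through boxes, none of which meets $\{\chi=1\}$. By Lemma \ref{boxes}(a), there is no such segment for large $j$. So $1+\zeta\mathcal N$ is invertible, and the lemma follows.
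\end{proof}

\begin{prop}\label{section}
For each $s$, the morphism $(r,J_s)$ is a quasi-isomorphism from $(s-L)|_{\cD_h}$ to $P_s|_\cA$.
\end{prop}

\begin{proof}
Suppose that $\omega'\in\cD_h$ and $v\in\cA$ satisfy $P_sv=J_s\omega'$. We claim that there is a unique $\omega\in\cD_h$ with $(s-L)\omega=\omega'$ and $r\omega=v$. By \eqref{parts}, the only candidate is $\omega=Q_s\omega'+I_sv$. By \eqref{jump}, its two restrictions to $\Sigma$ equal $v$. So it solves the equation, and it vanishes near $X^p$.

By ellipticity, $\WF(\omega)$ annihilates $V$. Suppose that $\xi\in\WF(\omega)\setminus\Gamma_K$. For $t\geq0$, the covector $\xi_t$ avoids $\Gamma_K\supset\WF(\omega')$. By propagation of singularities, it stays in $\WF(\omega)$. Its base point therefore never reaches $X^p$. At a crossing of $\mathring\Sigma$, integrating the equation in $u$ shows that $\xi_t\in\WF(v)$, so $q(\xi_t)\geq0$. This contradicts $(*)$, and the claim follows.

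The claim gives bijectivity on kernels and injectivity on cokernels. Surjectivity on cokernels follows from Lemma \ref{onto} and Proposition \ref{flat}(2).
\end{proof}

\subsection{The Ruelle zeta function}\label{sZ}
Let $R_K$ be the product \eqref{zeta} over the primitive closed orbits in $K$. Here $\rho(\gamma)$ is the action of $\phi_{\ell_\gamma}^*$ on a fibre of $F$ over $\gamma$. Let $\mathcal P_\gamma$ be the linearised Poincar\'e map. The number of closed orbits in $K$ grows at most exponentially with the period. So for $\mathrm{Re}\,s\gg1$ we can define
\[
Z_{K,k}(s)=\exp\Big(-\sum_{\gamma\subset K}\sum_{l\geq1}\frac{e^{-sl\ell_\gamma}}{l}\,\frac{\Tr[\rho(\gamma)^l]\,\Tr[\Lambda^k\mathcal P_\gamma^l]}{|\det(1-\mathcal P_\gamma^l)|}\Big).
\]

\begin{prop}\label{zetadet}
In degree $k$, we have $\detf P_s=Z_{K,k}(s)$. Hence $Z_{K,k}$ is entire, and $R_K(s)=\sdetf P_s$ is meromorphic.
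\end{prop}

\begin{proof}
The flat trace of $v\mapsto a\Phi^*v$ is the Atiyah-Bott sum over the fixed points of $\Phi$. So $\Tr^\flat\cL_s^j$ is a sum over closed orbits with $j$ marked crossings, one of which is a base point. Consider the $l$-th iterate of a primitive orbit $\gamma$. A set $\mathcal S$ of its crossings has weight $\prod_{\mathcal S}\chi\prod_{\mathcal S^c}(1-\chi)$. These weights add up to $1$. The empty set has weight $0$, because $\gamma$ meets $\{\chi=1\}$.

The pairs formed by $\mathcal S$ and a base point in $\mathcal S$ are counted modulo the free action of $\bZ/l$. Hence this iterate has total coefficient $1/l$ in $\sum_j\Tr^\flat\cL_s^j/j$. The sums converge absolutely for $\mathrm{Re}\,s\gg1$, which proves the first identity. The second follows from $\sum_k(-1)^k\Tr\Lambda^k\mathcal P=\det(1-\mathcal P)$, since $\det(1-\mathcal P_\gamma^l)$ has sign $(-1)^{\ind(\gamma)}\Delta(\gamma)^l$.
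\end{proof}

\subsection{A mapping cone}\label{sC}
Put $P=P_0$ and $J=J_0\iota$. Define an operator of degree $1$ on $A$ by
\begin{equation}\label{defn}
nv=-\sum_{l\geq1}w_{l-1}\,\Phi_l^*(d\chi\wedge v),\qquad d'=d-n.
\end{equation}
Like $\cL_s$, the operator $n$ belongs to $\fH$.

\begin{prop}\label{chain}
We have $d'^2=0$ and $Pd=d'P$. The map $\Psi=(r,J)$ is a chain map from $\Omega$ to $\Cone(P|_A)$, and from $\cD$ to $\Cone(P|_\cA)$.
\end{prop}

\begin{proof}
Write $J\omega=\sum_{l\geq0}w_lH_l\omega$, where $H_l\omega$ is the restriction to $\Sigma$ of $\int_{t_l}^{t_{l+1}}\phi_t^*\iota\omega\,dt$. Stokes' formula gives
\[
dH_l\omega+H_ld\omega=\Phi_{l+1}^*r\omega-\Phi_l^*r\omega,
\]
where the first term on the right is absent if $t_{l+1}=\infty$. Since $w_{l-1}-w_l=w_{l-1}\chi_l$, summation gives
\[
dJ\omega+Jd\omega=\sum_ldw_l\wedge H_l\omega-Pr\omega.
\]
By the Leibniz rule,
\[
\sum_ldw_l\wedge H_l\omega=-\sum_{j\geq1}w_{j-1}\,d\chi_j\wedge\sum_{l\geq j}\ \prod_{j<i\leq l}(1-\chi_i)\,H_l\omega.
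\]
The inner sum is $\Phi_j^*J\omega$, so the right-hand side is $nJ\omega$. Therefore
\begin{equation}\label{homotopy}
d'J\omega+Jd\omega=-Pr\omega.
\end{equation}
Apply $d'$, and use \eqref{homotopy} for $d\omega$. We get $d'^2J\omega=(Pd-d'P)r\omega$. By Lemma \ref{onto}, the forms $r\omega$ and $J\omega$ can be prescribed independently. So both operators vanish, and \eqref{homotopy} says that $\Psi$ is a chain map. The identities extend to currents by continuity.
\end{proof}

The map $\Psi$ sends $\cD_h$ into $\cA\oplus0$, and induces $(r,J_0)$ between the maps $\bar d$ of Section \ref{sDL}. By Proposition \ref{section}, it is a quasi-isomorphism on $\cD$, and it commutes with \eqref{pair}.

\section{Milnor metric}\label{S3}

Section \ref{sRes} describes the resonant states at zero, and Section \ref{sMilnor} uses them to define the metric. Section \ref{sComp} compares the result with the Morse function of Proposition \ref{morse}.

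\subsection{Resonant states at zero}\label{sRes}
We keep the notation of Section \ref{S2}, and put
\[
C_K=\{\omega\in\cD:\ L^j\omega=0\text{ for some }j\},\qquad C_{K,h}=C_K\cap\ker\iota.
\]
These are the generalised Pollicott-Ruelle resonant states at zero, as in \cite{DZ,DG16}. Their definition does not involve the boxes. Versions of the next proposition can be found in \cite{DG16,DR,Me,BS}; we include a proof in our setting.

\begin{prop}\label{resonant}
The complex $C_K$ is finite dimensional, $\iota$ is exact on it, and $C_K\subset\cD$ is a quasi-isomorphism. The order of vanishing of $Z_{K,k}$ at $0$ is $\dim C^k_{K,h}$.
\end{prop}

\begin{proof}
By Propositions \ref{flat} and \ref{zetadet}, $P_s$ is invertible for small $s\neq0$. Let $\omega\in C_{K,h}^k$ satisfy $L^j\omega=0$ and $L^{j-1}\omega\neq0$. By \eqref{parts},
\[
P_s^{-1}J_s\omega=\sum_{l<j}s^{-l-1}rL^l\omega.
\]
Proposition \ref{section} shows that $rL^{j-1}\omega\neq0$. By Proposition \ref{flat}(4), $j$ is thus at most the order of $Z_{K,k}$ at $0$. Also, $L$ is Fredholm of index $0$ on $\cD_h$. Hence $C_{K,h}$ is finite dimensional, and for large $j$,
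\begin{equation}\label{fitL}
\cD_h=C_{K,h}\oplus L^j\cD_h,
\end{equation}
with $L$ bijective on the second summand.

Given $\omega\in C_{K,h}$, choose $\omega'\in\cD$ with $\iota\omega'=\omega$. Then $L^j\omega'\in\cD_h$, so $L^{2j}\omega'\in L^j\cD_h=L^{2j}\cD_h$. Subtracting an element of $\cD_h$, we may therefore assume $\omega'\in C_K$. So $\iota$ is exact on $C_K$, and $C_K$ is finite dimensional. By \eqref{fitL}, the inclusion induces a quasi-isomorphism between the maps $\bar d$, and so is a quasi-isomorphism. The last assertion follows from Lemma \ref{reduction}, applied to
\begin{equation}\label{resmor}
(r,J_s):(s-L)|_{C_{K,h}}\longrightarrow P_s.\qedhere
\end{equation}
\end{proof}

\subsection{Definition of the metric}\label{sMilnor}
The exactness of $\iota$ gives
\[
\det H^\bullet(X^{p+1},X^p,F)\simeq\det C_K\simeq\det C_{K,h}\otimes(\det C_{K,h})^{-1}=\bC.
\]
Let $\sigma_K^0$ be the element corresponding to $1$. Under \eqref{pair}, it is $\tau(L|_{C_{K,h}})$. By Proposition \ref{resonant}, $R_K$ has order $m_K=\sum_k(-1)^k\dim C_{K,h}^k$ at $0$. Put
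\begin{equation}\label{sigmaK}
\sigma_K=\Big(\lim_{s\to0}s^{-m_K}R_K(s)\Big)\,\sigma_K^0\in\det H^\bullet(X^{p+1},X^p,F).
\end{equation}

If instead $K_p$ is a fixed point $x$, then $H^\bullet(X^{p+1},X^p,F)$ is $F_x$, placed in degree $\ind(x)$. The identification is by integration over the unstable disc.

\begin{defin}
Metrise $\det H^\bullet(X^{p+1},X^p,F)$ by $g^F_x$ if $K_p$ is a fixed point $x$, and by $\|\sigma_{K_p}\|=1$ otherwise. The \emph{Milnor metric} $\|\cdot\|^M_{\lambda,V}$ is the metric on $\lambda$ obtained from these by fusion.
\end{defin}

Theorem \ref{main} will show that it does not depend on the Smale filtration.

\begin{re}
For the rotation of $\bR/\ell\bZ$ with trivial coefficients, $C_K$ is spanned by $1$ and $dt$, and $R_K(s)=1-e^{-s\ell}$. So $\sigma_K=1\otimes(dt/\ell)^{-1}$ is the integral generator, in agreement with \cite[Section 1.2]{SY}.
\end{re}

\begin{proof}[Proof of Proposition \ref{introprop}]
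By Proposition \ref{resonant}, each pair $(X^{p+1},X^p)$ is acyclic, and each $R_K(0)$ is finite and non-zero. Thus $H^\bullet(X,F)=0$, and $\sigma_K=R_K(0)\cdot\mathbf 1$ by \eqref{sigmaK}. It remains to note that $R_\rho=\prod_KR_K$.
\end{proof}

\subsection{Comparison with the Morse function}\label{sComp}
Let $f$ be as in Proposition \ref{morse}. Fusion along its sublevel sets gives
\[
\det H^\bullet(X^{p+1},X^p,F)\simeq\bigotimes_{df(x)=0}(\det F_x)^{(-1)^{\ind(x)}}.
\]
The critical points lie in the boxes. So the chosen flat frames define an element $\sigma_f$ of this line.

\begin{thm}\label{comparison}
Up to sign, $\sigma_K=\sigma_f$.
\end{thm}

\begin{proof}
Apply Lemma \ref{reduction} to \eqref{resmor}. Since $\sdet((s-L)|_{C_{K,h}})=s^{m_K}$, Proposition \ref{zetadet} and \eqref{sigmaK} give
\begin{equation}\label{first}
\Psi(\sigma_K)=\tau(P).
\end{equation}

Choose regular values $-c_*=c_0<\dots<c_\nu=c_*$ of $f$ and $f_\pm$, with gaps less than $\delta_0/2$. We require each interval $(c_{k-1},c_k)$ to contain at most one critical value of $f$, and those which contain one to be short enough for the argument below. Let $\Omega^{(k)}$ and $A_\pm^{(k)}$ consist of the forms vanishing on $\{f\leq c_k\}$ and on $\{f_\pm\leq c_k\}$. The values at $x$ of $J\omega$, $\cL_0v$ and $nv$ only involve the orbit segment in Proposition \ref{morse}(4). By parts (3) and (4) of that proposition,
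\[
r\Omega^{(k)}\subset A_-^{(k)},\qquad J\Omega^{(k)}\subset A_+^{(k)},\qquad PA_-^{(k)}\subset A_+^{(k)},\qquad nA_+^{(k)}\subset A_+^{(k+2)}.
\]

Fuse the flat frames at the critical points of $f_\pm$ along the filtration $A_\pm^{(k)}$. This gives elements $\beta_\pm\in\det H(A,d)$, and $\beta'_+\in\det H(A,d')$. Theorem \ref{lefschetz}, with $\varphi=f_+$, shows that
\begin{equation}\label{second}
\tau(P)=\beta_+\otimes(\beta'_+)^{-1}.
\end{equation}
The construction of $\beta_\pm$ is the complexification of the same construction with coefficients $\bZ^{\mathrm{rk}F}$. The integral cohomology of $\Sigma$ is free and lies in degree $0$. So $\beta_+$ and $\beta_-$ both generate its determinant, and
\begin{equation}\label{third}
\beta_+=\beta_-.
\end{equation}

Now filter $\Cone(P|_A)$ by the subcomplexes $A_-^{(k)}\oplus A_+^{(k)}$. Then $\Psi:\Omega\to\Cone(P|_A)$ is filtered. We compute it on the graded piece of an interval $(c_{k-1},c_k)$. If the interval contains no critical value, both sides are acyclic. Otherwise it contains the value of one critical point $x=(y,\pm1)$ of $f$. Let $\mathbb D\subset\{|y|<2\}$ be the small descending disc of $f_\pm$ at $y$, with boundary in $\{f_\pm=c_{k-1}\}$. The graded piece of $A_\mp$ is acyclic. The cohomology of the graded piece of $A_\pm$ is identified with $F_x$ by integration over $\mathbb D$.

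If $x=(y,-1)$, the cohomology of the graded cone is identified with $F_x$ by $(a,b)\mapsto\int_{\mathbb D}a$. The composition with $\Psi$ is integration over $\mathbb D\times\{-1\}$, which is a descending disc of $f$ at $x$.

If $x=(y,1)$, then $f_-<c_{k-1}$ on $\mathbb D$, because the interval is short. So $Pa$ vanishes on $\mathbb D$ for $a\in A_-^{(k-1)}$, and the identification is $(a,b)\mapsto\int_{\mathbb D}b$. By Proposition \ref{morse}(4), a form $\omega\in\Omega^{(k-1)}$ contributes to $J\omega$ on $\mathbb D$ only inside the box of $x$. Hence
\[
\int_{\mathbb D}J\omega=\pm\int_{\mathbb D\times[-1,3]}\omega.
\]
The cell $\mathbb D\times[-1,3]$ has dimension $\ind(x)$, and its boundary lies in $\{f\leq c_{k-1}\}$. On this cell, $f$ attains its maximum only at $x$, where the maximum is non-degenerate. So the cell is again a descending disc of $f$ at $x$.

In both cases $\Psi$ induces $\pm1$ on $F_x$. By the properties of fusion,
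\[
\Psi(\sigma_f)=\beta_-\otimes(\beta_+')^{-1}.
\]
Together with \eqref{first}--\eqref{third}, this gives $\Psi(\sigma_f)=\Psi(\sigma_K)$.
\end{proof}

\begin{re}
Theorem \ref{comparison} determines $\sigma_K$ up to sign, and not only its norm. The signed number of critical points in each box is zero, so $\sigma_f$ does not depend on the frames. Outside the boxes, the straight homotopy from $V$ to $-\nabla f$ has no zeros. For an Anosov flow, $\sigma_f$ is thus the Morse-theoretic expression for the torsion \cite{Tu} of the Euler structure defined by $V$. We do not determine the sign.
\end{re}

\section{The Bismut-Zhang theorem for Axiom A flows}\label{S4}

Section \ref{sRS} states the results of \cite{BZ} that we need, in the normalisation of \cite{SY}. The proof of Theorem \ref{main} occupies Section \ref{sProof}.

\subsection{The Ray-Singer metric and the Mathai-Quillen current}\label{sRS}
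Let $\Box_k$ be the Hodge Laplacian on $F$-valued $k$-forms, and put $\zeta(s)=-\sum_k(-1)^kk\Tr\Box_k^{-s}$, omitting the kernels. The Ray-Singer metric $\|\cdot\|^{RS,2}_\lambda$ is $e^{\zeta'(0)}$ times the square of the $L^2$ metric induced on $\lambda$ by the harmonic forms.

The current $\psi=\psi(TX,\nabla^{TX})$ has degree $m-1$ on the total space of $TX$, and takes values in the orientation bundle \cite[Section III]{BZ}. Off the zero section it is smooth, and $d\psi$ is the pull-back of the Euler form $e(TX,\nabla^{TX})$. If a vector field $Y$ has non-degenerate zeros, then $Y^*\psi$ is defined, and
\begin{equation}\label{dpsi}
d(Y^*\psi)=e(TX,\nabla^{TX})-\sum_{Y(x)=0}\epsilon_x\delta_x,
\end{equation}
where $\epsilon_x$ is the Poincar\'e-Hopf index. For $Y=-V$, and for the gradient of a Morse function, $\epsilon_x=(-1)^{\ind(x)}$.

Let $f$ be a Morse function on $X$ with distinct critical values. Let $\nabla f$ be its gradient for an auxiliary metric, chosen so that Smale's transversality condition holds. The Milnor metric $\|\cdot\|^M_{\lambda,-\nabla f}$ of \cite{BZ} is obtained by fusing the metrics $g^F_x$ at the critical points along the sublevel sets of $f$; see \cite[Section 2.4]{SY}.

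\begin{thm}[{\cite[Theorem 0.2]{BZ}}]\label{BZ}
In this situation,
\[
\log\left(\frac{\|\cdot\|^{RS,2}_{\lambda}}{\|\cdot\|^{M,2}_{\lambda,-\nabla f}}\right)=-\int_X\theta(F,g^F)\,(\nabla f)^*\psi.
\]
\end{thm}

\subsection{Proof of Theorem \ref{main}}\label{sProof}
We first assemble a Morse function on $X$. If $K_p$ is not a fixed point, use on $W_p$ the function of Proposition \ref{morse}.

Suppose that $K_p=\{x\}$. By \cite{Co,Wi}, there is a smooth function $f_1$ with $Vf_1<0$ on $W_p\setminus\{x\}$. Let $f_2$ be a function which, near $x$, is a quadratic form for which $Vf_2$ has a non-degenerate maximum at $x$. Put $f=Cf_1+f_2$ with $C$ large. Then $Vf<0$ on $W_p\setminus\{x\}$, and $Vf$ has a non-degenerate maximum at $x$. So the Hessian of $f$ at $x$ is negative on $E^u_x$ and positive on $E^s_x$.

Adjust these functions in collars of the $\partial X^p$, keeping $Vf<0$, and add constants. They then glue to a Morse function $f$ on $X$ with distinct critical values, of which the $X^p$ are sublevel sets. Outside the interiors of the boxes and the fixed points of $V$, we have $Vf<0$.

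By Theorem \ref{BZ}, equation \eqref{eqmain} is equivalent to
\begin{equation}\label{last}
\log\left(\frac{\|\cdot\|^{M,2}_{\lambda,-\nabla f}}{\|\cdot\|^{M,2}_{\lambda,V}}\right)=\int_X\theta(F,g^F)\,\big((\nabla f)^*\psi-(-V)^*\psi\big).
\end{equation}
Replace $g^F$ by another metric $g'^F$, and put $\varphi=\log\det((g^F)^{-1}g'^F)$. Then $\theta(F,g^F)$ changes by $d\varphi$. By \eqref{dpsi}, the right-hand side of \eqref{last} changes by
\[
\sum_{df(x)=0}(-1)^{\ind(x)}\varphi(x)-\sum_{V(x)=0}(-1)^{\ind(x)}\varphi(x).
\]
The left-hand side changes by the same amount, because the elements $\sigma_K$ do not depend on $g^F$. It is therefore enough to prove \eqref{last} for a single metric.

Choose $g^F$ flat near the boxes and near the fixed points, with the chosen frames orthonormal. Each element $\sigma_f$ then has norm $1$ for the metric defined by the critical points. By Theorem \ref{comparison}, the two Milnor metrics agree on every factor $\det H^\bullet(X^{p+1},X^p,F)$. So the left-hand side of \eqref{last} is zero.

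The closed form $\theta=\theta(F,g^F)$ now has compact support in the open set $O=\{Vf<0\}$. On $O$, the vector field $Y_t=(1-t)\nabla f-tV$ satisfies $df(Y_t)>0$ for $0\leq t\leq1$. Hence $Y:[0,1]\times O\to TX$ avoids the zero section, and
\[
d(\theta\wedge Y^*\psi)=-\theta\wedge e(TX,\nabla^{TX})=0
\]
for reasons of degree. By Stokes' formula, the right-hand side of \eqref{last} is zero as well. This proves Theorem \ref{main}.\qed

\end{document}
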